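# Intrinsic pseudo-volume forms and the Kähler–Einstein equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the intrinsic pseudo-volume form $\Phi_{X,an}$ that Voisin defined by means of $K$-correspondences, and its logarithmic version $\Phi_{X,D}$, due to Dedieu. On every open subset of a projective or Stein manifold, $\Phi_{X,an}$ is the largest subsolution of the Kähler–Einstein equation. For a projective pair with reduced normal crossing boundary, $\Phi_{X,D}$ is therefore the singular Kähler–Einstein volume form, and its total mass is an explicit multiple of the volume of $K_X+D$. The main step is a sharp converse to the Ahlfors–Schwarz lemma for $K$-correspondences.

## Introduction

The Poincaré metric of a hyperbolic Riemann surface has two descriptions. It is the smallest metric obtained by pushing forward that of the unit disc $\mathbf D$ by holomorphic maps, and it is the largest metric of curvature at most $-4$. On a manifold $X$ of dimension $n$, the first description leads to the Kobayashi–Eisenman pseudo-volume form $\Psi_X$. The second leads to the Kähler–Einstein equation
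$$(i\partial\bar\partial\log\mu)^n=4^n\,n!\,\mu \tag{1}$$
for a volume form $\mu$. By the Ahlfors–Schwarz lemma, subsolutions of (1) lie below $\Psi_X$, which is why $\Psi_X$ is generically positive on manifolds of general type. The two objects differ already on the ball. Kobayashi conjectured that they at least vanish generically on the same projective manifolds, but Wu and Zhou [WZ] have recently disproved this.

Voisin [Vo] defined a smaller form $\Phi_{X,an}$ by allowing multivalued maps from $\mathbf D^n$ whose Jacobian stays holomorphic, which she called $K$-correspondences. She proved that the Ahlfors–Schwarz lemma survives. She also computed $\Phi_{X,an}$ on quotients of the polydisc and showed that it vanishes on three large classes of Calabi–Yau manifolds. Dedieu [De] extended the theory to pairs $(X,D)$. He proved generic positivity of $\Phi_{X,D}$ when $K_X+D$ is ample and vanishing for many log-$K$-trivial pairs, and he conjectured generic vanishing whenever $K_X+D$ is not big.

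We show that, with correspondences in place of maps, the two descriptions agree in every dimension.

**Theorem 1.** *Let $X$ be an open subset of a projective or Stein manifold. Then $\Phi_{X,an}$ is the largest subsolution of (1) on $X$.*

Subsolutions are defined in Section 1. For projective pairs, the theorem takes the following form.

**Theorem 2.** *Let $X$ be a connected projective manifold of dimension $n$, and $D$ a reduced normal crossing divisor, possibly zero. Then*
$$\int_X\Phi_{X,D}=\frac{\pi^n}{2^n\,n!}\,\operatorname{vol}(K_X+D).$$
*If $K_X+D$ is big, $\Phi_{X,D}$ is the singular Kähler–Einstein volume form of $(X,D)$: it is the only solution of (1) on $X\setminus D$, in the non-pluripolar sense, with plurisubharmonic logarithm and with this mass. Otherwise $\Phi_{X,D}$ is identically zero.*

Thus, when $K_X$ is ample, $\Phi_{X,an}$ is the volume form of the Aubin–Yau metric, and in particular it is real analytic. For every projective $X$ it is a birational invariant. The case of volume zero gives Dedieu's conjecture for reduced $D$. We do not treat the boundaries with a negative part allowed in [De], and we obtain no upper bound for $\Psi_X$.

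Both theorems come from a converse to the Ahlfors–Schwarz lemma, whose compact case is as follows. We write $\kappa_n$ for the Poincaré volume form of $\mathbf D^n$ and $R_f$ for the ramification divisor of a map $f$.

**Theorem 3.** *Let $X$ be projective of dimension $n\ge2$, and let $\omega$ be a Hermitian metric with $i\partial\bar\partial\log\omega^n\le4\omega$. Let $x\in X$ and $0<a<1$. There are a bounded domain $\Omega\subset\mathbf C^n$ containing $0$, a proper holomorphic map $f:\Omega\to\mathbf D^n$ and a holomorphic map $g:\Omega\to X$, both étale at $0$, such that*
$$R_f=R_g,\qquad g(0)=x,\qquad g^*(\omega^n/n!)=a^{2n}f^*\kappa_n\ \text{ at }0 .$$

Lower bounds for the volume form of a Kähler metric with Ricci curvature bounded below were recently obtained from extremal discs by OpenAI [OAI] and Zhang [Zh]. Those bounds involve the Kobayashi–Royden metric. Here we must construct $n$-dimensional objects with an exact condition on their ramification.

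We increase $a$ in small steps. At each step we take a small ball in $X$, attach a previously constructed correspondence at every point of its boundary, and approximate the union by a single correspondence. This plan follows Poletsky's method for analytic discs [Po] and Gaveau's control-theoretic view of the Monge–Ampère equation [Ga]. The resulting domains resemble Bishop's special analytic polyhedra [Bi].

The difficulty is to preserve the equality $R_f=R_g$. We do this with a ramified self-map of $\mathbf C^n$, built from theta functions, which commutes with a Heisenberg lattice. Periodicity reduces the uniform estimates to Serre vanishing on one compact complex space, so the singularities of the map need not be analysed.

Section 1 contains the definitions and the lower bound. Section 2 deduces Theorems 1 and 2 from a version of Theorem 3. That version is proved in Section 3, using a gluing result established in Section 4.

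## 1. Log-$K$-correspondences and subsolutions

### 1.1 Definitions and basic properties

Let $dV$ be Lebesgue measure on $\mathbf C^n$. For $0\le k\le n$, put $\Delta_k=\{z_{n-k+1}\cdots z_n=0\}$ and
$$\kappa_{n,k}=\prod_{j\le n-k}(1-|z_j|^2)^{-2}\prod_{j>n-k}\bigl(|z_j|\log|z_j|^2\bigr)^{-2}\,dV .$$
The universal covering $\mathbf D^n\to\mathbf D^n\setminus\Delta_k$ pulls $\kappa_{n,k}$ back to $\kappa_n=\kappa_{n,0}$. Throughout, $D$ is reduced with normal crossings. A pseudo-volume form on $(X,D)$ is a pseudo-metric on $-(K_X+D)$.

**Definition 1.1** ([Vo], [De]). Let $\Sigma\subset\mathbf D^n\times X$ be a closed analytic subset of dimension $n$, proper over $\mathbf D^n$, with both projections generically of maximal rank on each component. Let $f,g$ be the projections from a desingularization $\tilde\Sigma$. Then $\Sigma$ is a *log-$K$-correspondence* from $(\mathbf D^n,\Delta_k)$ to $(X,D)$ if
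$$R_f-f^*\Delta_k\le R_g-g^*D .$$
If equality holds near $\sigma\in\tilde\Sigma$, then $f^*\kappa_{n,k}$ determines a logarithmic volume element at $g(\sigma)$. The infimum of these elements over all $k,\Sigma,\sigma$ is $\Phi_{X,D}$. For $D=0$, the infimum with $k=0$ is $\Phi_{X,an}$.

For $\mu=e^u\,dV$ in local coordinates, equation (1) reads $\det(u_{j\bar k})=2^ne^u$. Consider the following condition on a $C^2$ function $\psi$ at a point:
$$(\psi_{j\bar k})>0\quad\text{and}\quad\det(\psi_{j\bar k})\ge2^ne^\psi. \tag{2}$$
It is a closed condition on the $2$-jet of $\psi$.

**Definition 1.2.** A pseudo-volume form $e^u\,dV$, with $u$ upper semicontinuous and valued in $[-\infty,\infty)$, is a *subsolution* if every $C^2$ function touching $u$ from above at a point satisfies (2) there. A smooth volume form $e^\psi dV$ is a *strict supersolution* if (2) fails at every point.

Subsolutions are stable under étale pull-back, finite maxima and decreasing limits. On a connected manifold, a nonzero $\mu=e^udV$ is a subsolution if and only if $u$ is plurisubharmonic and its non-pluripolar Monge–Ampère measure satisfies
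$$\langle(i\partial\bar\partial u)^n\rangle\ge4^nn!\,\mu. \tag{3}$$
For bounded $u$ this is proved in [EGZ2, §1]. The general case follows by applying it locally to $\max(u,|z|^2-C)$ and letting $C\to\infty$.

### 1.2 The Ahlfors–Schwarz inequality

We need the lower bounds of [Vo] and [De] for singular subsolutions.

**Proposition 1.3.** *Let $\mu$ be a subsolution on $X\setminus D$. Then $\mu$ extends to a pseudo-volume form on $(X,D)$ with plurisubharmonic local weights, and $\mu\le\Phi_{X,D}$.*

**Proof.** First let $e^vdV$ be a nonzero subsolution on the complement of a proper analytic subset $A\subset\mathbf D^n$, with $v$ locally bounded above near $A$. For $s<1$, let $e^{v_s}dV$ be the Poincaré form of $s\mathbf D^n$. Choose a holomorphic function $h\not\equiv0$ vanishing on $A$, with $|h|\le1$ on $s\mathbf D^n$.

The function $v+\varepsilon\log|h|-v_s$ attains its maximum $m$ at a point where $h\ne0$. There, (2) applied to $v_s-\varepsilon\log|h|+m$ gives $m\le0$. Letting $\varepsilon\to0$ and $s\to1$, we get $e^vdV\le\kappa_n$. Passing to the universal covering gives the same statement on $\mathbf D^n\setminus\Delta_k$, with $\kappa_{n,k}$.

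In particular $\mu\le\kappa_{n,k}$ in charts adapted to $D$. Hence the logarithmic weights of $\mu$ are locally bounded above, and they extend as plurisubharmonic functions.

For a log-$K$-correspondence, write
$$g^*\mu=e^w f^*\bigl(|z_{n-k+1}\cdots z_n|^{-2}dV\bigr).$$
The inequality of divisors makes $w$ plurisubharmonic on $\tilde\Sigma$. Outside a proper analytic subset of $\mathbf D^n$, the correspondence consists locally of finitely many étale maps to $X\setminus D$. The maximum of the pull-backs of $\mu$ by these maps is a subsolution. It is locally bounded above on $\mathbf D^n\setminus\Delta_k$ because $f$ is proper.

Thus $g^*\mu\le f^*\kappa_{n,k}$ almost everywhere. The inequality holds everywhere, since $w$ is plurisubharmonic and $\kappa_{n,k}$ is continuous as a logarithmic pseudo-volume form. □

## 2. Curvature arguments

In this section $X$ is as in Theorem 1. Fix a Hermitian metric $\omega_0$ and a smooth function $\varphi\ge0$ with compact support, and set $U=\{\varphi>0\}$. For a large constant $C$, the metric $\omega_1=C\varphi^{-2}\omega_0$ on $U$ satisfies
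$$-\omega_1\le i\partial\bar\partial\log\omega_1^n\le\omega_1 .$$
Let $\mathcal V$ be the set of strict supersolutions on $U$ that equal $\omega_1^n/n!$ outside a compact subset. It contains $\omega_1^n/n!$.

### 2.1 The envelope of supersolutions

**Lemma 2.1.** *Let $\nu\in\mathcal V$, and let $\nu'$ be a strict supersolution on an open set $V\subset U$ such that $\{\nu'\le\nu\}\subset V$ is compact. For every $\varepsilon>0$ there is $\nu''\in\mathcal V$ with $\nu''\le\nu$ on $U$ and $\nu''\le e^\varepsilon\nu'$ on $V$.*

**Proof.** By Sard's theorem, we may multiply $\nu'$ by a constant in $(1,e^\varepsilon)$ so that $0$ is a regular value of $w=\log(\nu'/\nu)$. Then $\{w\le\eta\}$ is compact for small $\eta>0$. Take a smooth concave function $\chi$ with $\chi(s)=\min(s,0)$ for $|s|\ge1$ and $\chi''<0$ on $(-1,1)$. Put $\nu''=e^{\eta\chi(w/\eta)}\nu$, extended by $\nu$ outside $V$.

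It remains to check that $\nu''$ is a strict supersolution on $\{|w|\le\eta\}$. There it is within a factor $e^{O(\eta)}$ of both $\nu$ and $\nu'$, and
$$i\partial\bar\partial\log\nu''=(1-\chi')\,i\partial\bar\partial\log\nu+\chi'\,i\partial\bar\partial\log\nu'+\eta^{-1}\chi''\,i\partial w\wedge\bar\partial w .$$
Where $\chi'$ is close to $0$ or $1$, condition (2) fails by strictness. Elsewhere the last term produces a negative eigenvalue when $\eta$ is small. □

**Proposition 2.2.** *The form $\mu_U=\inf_{\nu\in\mathcal V}\nu$ is a subsolution on $U$.*

**Proof.** It is upper semicontinuous. Suppose that a test function touching from above at $x$ violates (2). Perturbing it, we obtain a strict supersolution $\nu'$ near a small closed ball centred at $x$, with $\nu'(x)<\mu_U(x)$ and $\nu'>\mu_U$ on the boundary sphere.

Lemma 2.1 applies to $\nu_1$ and $e^\varepsilon\nu_2$ for any $\nu_1,\nu_2\in\mathcal V$. By compactness, it therefore provides a single $\nu\in\mathcal V$ with $\nu<\nu'$ on the sphere. Applying the lemma once more, on the ball, gives an element of $\mathcal V$ smaller than $\mu_U$ at $x$. This is a contradiction. □

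### 2.2 Identification of the pseudo-volume forms

Sections 3 and 4 prove the following statement. Theorem 3 is the case $\varphi=1$.

**Theorem 2.3.** *Assume $n\ge2$. Let $\omega$ be a continuous Hermitian metric on $U$, uniformly equivalent to $\omega_1$. Suppose that $\nu=\omega^n/n!$ is smooth, equals $\omega_1^n/n!$ outside a compact set, and satisfies $i\partial\bar\partial\log\nu\le4\omega$. Then the conclusion of Theorem 3 holds for $(U,\omega)$.*

**Proof of Theorem 1.** By Proposition 1.3, it suffices to bound $\Phi_{X,an}$ above by a subsolution. If $n=1$, then $\Psi_X$ is such a bound, by uniformization. Assume $n\ge2$.

Let $\nu\in\mathcal V$, and let $\beta$ be the positive part of $\frac14i\partial\bar\partial\log\nu$ relative to $\omega_1$. Since $\beta^n<n!\,\nu$, there is a unique continuous function $s>0$ with $(\beta+s\omega_1)^n=n!\,\nu$. Outside a compact set, $3/4\le s\le1$. So Theorem 2.3 applies to $\omega=\beta+s\omega_1$.

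For the resulting maps, $\Sigma=(f,g)(\Omega)$ is analytic and proper over $\mathbf D^n$, and $\Omega\to\Sigma$ is finite. The ratio of the two Jacobians is meromorphic on the normalization of $\Sigma$. It is holomorphic and nowhere zero, because its pull-back to $\Omega$ is. Thus $\Sigma$ is a $K$-correspondence, with equality of ramification divisors everywhere. We get $\Phi_{U,an}\le a^{-2n}\nu$ for all $a<1$, hence $\Phi_{U,an}\le\mu_U$. Propositions 1.3 and 2.2 give equality.

Now exhaust $X$ by an increasing sequence of such sets $U$. The subsolutions $\Phi_{U,an}$ decrease to a subsolution on $X$ that dominates $\Phi_{X,an}$. □

**Proof of Theorem 2.** Let $\mu=\Phi_{X\setminus D,an}$. On $X\setminus D$ we have $\Phi_{X,D}\le\mu$ by definition. Along $D$, the logarithmic form $\Phi_{X,D}$ vanishes, as one sees from a chart. Theorem 1 and Proposition 1.3 therefore give $\Phi_{X,D}=\mu$.

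If $\mu\not\equiv0$, its weights define a closed positive current $T\in2\pi c_1(K_X+D)$. The non-pluripolar mass of such a current is at most the volume of its class [BEGZ, §1]. By (3),
$$0<4^nn!\int\mu\le\int\langle T^n\rangle\le(2\pi)^n\operatorname{vol}(K_X+D). \tag{4}$$
This settles the case where $K_X+D$ is not big.

Otherwise $(X,(1-\varepsilon)D)$ is a klt pair of log general type for small rational $\varepsilon>0$. Its log canonical model exists [BCHM] and carries a singular Kähler–Einstein metric [EGZ1]. This gives a solution $\mu_\varepsilon$ of (1) on $X\setminus D$, with plurisubharmonic logarithm and
$$4^nn!\int\mu_\varepsilon=(2\pi)^n\operatorname{vol}(K_X+(1-\varepsilon)D).$$
We have $\mu_\varepsilon\le\mu$. By continuity of the volume, the last two inequalities in (4) are equalities, and hence so is (3). Any other solution lies below $\mu$, and equals it if the masses agree. □

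**Remark 2.4.** The uniqueness in Theorem 2 implies that $\Phi_{X,an}$ is preserved by pull-back under birational morphisms of projective manifolds.

On a smoothly bounded strictly pseudoconvex domain in $\mathbf C^n$, the Cheng–Yau volume form [CY] tends to infinity at the boundary. By the maximum principle it is the largest subsolution, so it equals $\Phi_{X,an}$. On the unit ball,
$$\Phi_{X,an}=\Bigl(\frac{n+1}2\Bigr)^n\frac{dV}{(1-|z|^2)^{n+1}},\qquad\text{whereas}\qquad \Psi_X=n^n\frac{dV}{(1-|z|^2)^{n+1}} .$$

## 3. Construction of $K$-correspondences

From now on $n\ge2$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the maximum norm. A *family* of holomorphic maps near a compact set is defined on a common neighbourhood and depends continuously on a parameter in a compact metric space.

### 3.1 Models and covers

**Definition 3.1.** A *model* $(K,t)$ consists of a compact polynomially convex set $K\subset\mathbf C^n$ with $0$ in its interior, and a function $t$ holomorphic near $K$ with $t(0)\ne0$. A map, or a family of maps, to an $n$-dimensional manifold is *adapted* if its ramification divisor is $\operatorname{div}t$ on a neighbourhood of $K$.

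A *cover* $(K,f)$ consists of such a set $K$ and a holomorphic map $f$ from a neighbourhood of $K$ to $\mathbf C^n$, with
$$f(0)=0,\qquad \operatorname{Jac}f(0)=1,\qquad \|f\|\le2\text{ on }K,\qquad\|f\|>1\text{ on }\partial K .$$
Its model is $(K,\operatorname{Jac}f)$.

For a cover, the component $\Omega$ of $0$ in $K\cap f^{-1}(\mathbf D^n)$ is a domain, and $f:\Omega\to\mathbf D^n$ is proper.

The hypothesis on $X$ enters only through the next lemma, which is Jouanolou's device.

**Lemma 3.2.** *Let $M$ be projective or Stein. There are a closed submanifold $\hat M\subset\mathbf C^N$ and a holomorphic map $\varrho$ from a neighbourhood of $\hat M$ to $M$ with the following properties. The restriction $\varrho|_{\hat M}$ is a submersion with a continuous section. Every family of maps to $M$, defined near a compact polynomially convex set, lifts to $\hat M$. At one point, any continuous family of lifts of the $q$-jets may be prescribed.*

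**Proof.** A closed submanifold of $\mathbf C^N$ is a holomorphic retract of a neighbourhood. If $M$ is Stein, take $\hat M=M$.

If $M$ is projective, let $\hat M$ be the manifold of rank one projectors whose image is a point of $M$. It is an affine bundle over $M$, and the orthogonal projectors form a continuous section. A single map lifts by Cartan's Theorem B. Nearby maps lift by keeping the same kernels, and a partition of unity in the parameter lifts the family. Finally, if $G$ is a lift and $J$ is a polynomial representing the prescribed jet, then $G+GJ(1-G)$ is a lift with that jet. □

### 3.2 Prescribing jets

After passing to a finite cover, we can change the jet of an adapted map at $0$ freely, provided its value and Jacobian are kept. The reduction to elementary jets is in the spirit of Andersén–Lempert theory [AL].

**Lemma 3.3.** *Let $(K,t)$ be a model, $q\ge2$ and $\varepsilon>0$. Let $\beta_\tau$ be a family of $q$-jets of maps $(\mathbf C^n,0)\to(\mathbf C^n,0)$ whose linear parts form a null-homotopic map to $SL_n(\mathbf C)$. There are a proper polynomial map $P$, fixing $0$ and étale there, and a family of maps $Q_\tau$ near $K^*=P^{-1}(K)$ such that:*

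- *$Q_\tau$ has jet $\beta_\tau$ at $0$, and $|Q_\tau-P|<\varepsilon$;*
- *$(t\circ Q_\tau)\operatorname{Jac}Q_\tau$ is a unit times $t^*=(t\circ P)\operatorname{Jac}P$.*

In particular, if $g$ is adapted to $(K,t)$ and $\varepsilon$ is small, then $g\circ Q_\tau$ is adapted to $(K^*,t^*)$. This model does not depend on $\tau$.

**Proof.** If the lemma holds for two families of jets and all models, it holds for their composition, by applying it twice. Every family as in the statement is a finite composition of families of two types:
$$\text{(a)}\ \ y+c_\tau\ell(y)e',\qquad\qquad\text{(b)}\ \ y+\ell(y)^2c_\tau(y).$$
Here $\ell\ne0$ is a fixed linear form. In (a), $e'\in\ker\ell$ is fixed and $c_\tau\in\mathbf C$. In (b), $c_\tau$ is a polynomial map.

Indeed, a null-homotopic map to $SL_n$ is a product of maps close to the identity, hence a product of elementary matrices with continuous entries. The higher terms are then corrected degree by degree, since finitely many squares $\ell^2$ span the quadratic forms.

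Choose $e$ with $\ell(e)=1$, write $s=\ell(y)$, and for small $\eta>0$ set
$$P(y)=y+(s/\eta)^{q+1}e .$$
On the preimage of a bounded set, $s=O(\eta)$. Let $b$ be the Taylor polynomial of order $q$ of $1/t$ at $0$. In the two cases put
$$Q_\tau=P+c_\tau s\,(tb)(P)\,e',\qquad\qquad Q_\tau=P+a(s)\,(tbc_\tau)(P),$$
where
$$a(s)=s^2+\tfrac{2(q+1)}{q+2}\,s\,(s/\eta)^{q+1}.$$
The jets are correct, $Q_\tau-P=O(\eta)$, and $t\circ Q_\tau=(1+O(\eta))\,t\circ P$.

In case (a), $\ell\circ Q_\tau=\ell\circ P$, and
$$\operatorname{Jac}Q_\tau=\bigl(1+c_\tau s\,\partial_{e'}(tb)(P)\bigr)\operatorname{Jac}P.$$
In case (b), $da=2s\,d(\ell\circ P)$, so $dQ_\tau=(I+O(\eta))\,dP$ with a holomorphic first factor. □

**Lemma 3.4.** *Let $L\subset\mathbf C^n$ be a compact set whose polynomial hull $\hat L$ does not contain $0$, and let $B\subset\mathbf C^n\setminus\{0\}$ be an open ball. For every $q$, some automorphism of $\mathbf C^n$ has the $q$-jet of the identity at $0$ and maps $L$ into $B$.*

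**Proof.** We use [Fo, Proposition 2.1]: given a compact polynomially convex set and two points outside it, some automorphism is arbitrarily close to the identity on the set and maps one point to the other with any prescribed invertible jet. Choose an affine automorphism $\alpha$ with $\alpha(\hat L)\subset B$. Apply the result to $\alpha(\hat L)$, the points $\alpha(0)$ and $0$, and the jet of $\alpha^{-1}$. Then compose with $\alpha$. □

### 3.3 Gluing along the Heisenberg group

Write $z=(z',z_n)\in\mathbf C^{n-1}\times\mathbf C$, and put
$$\rho(z)=\operatorname{Re}z_n+\tfrac12|z'|^2,\qquad p*w=\Bigl(p'+w',\ p_n+w_n-\sum_{j<n}\bar p_jw_j\Bigr),\qquad\lambda\cdot z=(\lambda z',\lambda^2z_n).$$
The law $*$ makes $\mathbf C^n$ a group, and $\rho$ is a homomorphism to $\mathbf R$. Left translations are complex affine with Jacobian $1$. The dilations with $\lambda>0$ are group automorphisms.

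Let $\mathbf S=\{\rho\le0\}$ be the closed Siegel domain and $\mathbf H=\{\rho=0\}$ the Heisenberg group. Put $o=(0,-1)$ and $p(z)=(z',z_n-\rho(z))\in\mathbf H$.

**Proposition 3.5.** *There are an integer $q\ge3$ and an open ball $B\subset\mathbf C^n\setminus\{0\}$, depending only on $n$, with the following property.*

*Let $(K,t)$ be a model with $K\cap\{t=0\}\subset B$. Let $\Pi\subset\operatorname{int}\Pi'$ be compact convex sets with $o\in\operatorname{int}\Pi$, and let $\lambda$ be holomorphic and nowhere zero near $\Pi'$. Then there are holomorphic maps $y_\delta$ to $\mathbf C^n$ and holomorphic functions $T_\delta$, defined near $\Pi'$ for $\delta>0$, such that the following holds with $K_\delta=\Pi\cap y_\delta^{-1}(K)$.*

*(i) As $\delta\to0$, the maps $y_\delta$ tend to $0$ uniformly on $\Pi\cap\mathbf S$, and $\limsup\max_{K_\delta}\rho\le0$. The diameters of the components of $\Pi\cap y_\delta^{-1}(B)$ tend uniformly to $0$.*

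*(ii) Let $M$ be an open subset of a projective or Stein $n$-fold. Let $g_0$ be an étale map from a neighbourhood of $\Pi'\cap\mathbf S$ to $M$, and $(g_p)_{p\in\Pi'\cap\mathbf H}$ an adapted family of maps to $M$, with*
$$g_p(\lambda(p)\cdot w)=g_0(p*w)+O(|w|^{q+1}). \tag{5}$$
*For every $\varepsilon>0$ and all small $\delta$, there is a holomorphic map $\tilde g$ from a neighbourhood of $K_\delta$ to $M$ such that:*

- *$R_{\tilde g}=\operatorname{div}T_\delta+\operatorname{div}(t\circ y_\delta)$;*
- *$\tilde g$ and $g_0$ have the same $1$-jet at $o$;*
- *for $z\in K_\delta$, the point $\tilde g(z)$ is $\varepsilon$-close to $g_0(z)$ if $\rho(z)\le0$, and to $g_{p(z)}(y_\delta(z))$ if $\rho(z)\ge0$.*

*If the maps $g_0,g_p$ vary in a family, the maps $\tilde g$ can be chosen to form a family.*

Here and below, the index $0$ denotes the map on the Siegel domain, and $p$ denotes a point of $\mathbf H$. The proof is given in Section 4.

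### 3.4 Proof of Theorem 2.3

**Lemma 3.6.** *There are constants $r_0,C>0$ and étale maps $e_E:\{|\zeta|<r_0\}\to U$, depending continuously on a point $x\in U$ and an $\omega$-isometry $E:\mathbf C^n\to T_xU$, such that*
$$e_E(0)=x,\qquad de_E(0)=E,\qquad e_E^*\nu\le\exp(2|\zeta|^2+C|\zeta|^3)\,dV .$$

**Proof.** Apply Lemma 3.2 to the ambient manifold. Choose a continuous section $x\mapsto\hat x$ and a continuous complex linear right inverse $\sigma_x$ of $d\varrho$ at $\hat x$. Start with the map $\zeta\mapsto\varrho(\hat x+\sigma_xE\zeta)$.

The $\omega_0$-norm of $E$ is $O(\varphi(x))$. Hence, on a ball of fixed radius, this map is étale, and the pull-back of $\varphi/\varphi(x)$ stays in $[1/2,2]$ with bounded derivatives. The logarithm of the density of the pull-back of $\nu$ is therefore, uniformly in $E$,
$$2\operatorname{Re}P_E(\zeta)+L_E(\zeta)+O(|\zeta|^3).$$
Here $P_E$ is a holomorphic polynomial of degree at most $2$, with bounded coefficients and $P_E(0)=0$. The Hermitian form $L_E$ satisfies $L_E(\zeta)\le2|\zeta|^2$ by the curvature hypothesis. Replacing the coordinate $\zeta_1$ by $\int_0^{\zeta_1}e^{P_E}d\zeta_1$ removes the first term. □

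Let $\mathcal F_a$ be the space of linear maps $A=bE:\mathbf C^n\to T_xU$, where $x\in U$, $E$ is an isometry and $0<b\le a$. Put $h_A(\zeta)=e_E(b\zeta)$. Theorem 2.3 follows once we prove the following statement for every $a<1$.

$(\mathcal P_a)$ *For every compact set $\mathcal T\subset\mathcal F_a$, there are a cover $(K,f)$ and an adapted family $(g^A)_{A\in\mathcal T}$ of maps to $U$ with $g^A(0)=x$ and $dg^A(0)=A$.*

For small $a$, take $K=\{\|y\|\le2\}$, $f=\mathrm{id}$ and $g^A=h_A$. Now fix $a_*<1$, and choose $0<r<\min(r_0,1/10)$ so small that
$$\theta^{2n}:=\exp\bigl(-2(1-a_*^2)r^2+Cr^3\bigr)<1 .$$
It suffices to prove that $(\mathcal P_{\theta a})$ implies $(\mathcal P_a)$ for $a\le a_*$. Fix a compact set $\mathcal T\subset\mathcal F_a$.

**Step 1. The correspondences to be attached.** For $A\in\mathcal T$ and $|\zeta|=r$, polar decomposition gives
$$e^{-r^2/n}\,dh_A(\zeta)=A'S,$$
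where $A'=A'(A,\zeta)$ is a positive multiple of an isometry and $S$ is positive Hermitian with determinant $1$. By Lemma 3.6, $A'\in\mathcal F_{\theta a}$. Apply $(\mathcal P_{\theta a})$ to the compact set of these $A'$. We obtain a cover $(K,f)$ and maps $g^{A'}$.

Put
$$m_\zeta(w)=\Bigl(\frac{w_j+\zeta_j}{1+\bar\zeta_jw_j}\Bigr)_j,\qquad s_\zeta=\Bigl(e^{-r^2}\prod_j(1-|\zeta_j|^2)^{-1}\Bigr)^{1/n}\in[1,2],\qquad f^\zeta=m_\zeta(s_\zeta f).$$
The maps $f^\zeta$ are adapted, with $f^\zeta(0)=\zeta$ and $\operatorname{Jac}f^\zeta(0)=e^{-r^2}$. By compactness, there is $0<\eta<1/4$ such that $\|f^\zeta\|\ge1+3\eta$ on $\partial K$.

**Step 2. Passage to the Siegel domain.** The Cayley map
$$c(z)=\frac r{1-z_n}\,(\sqrt2\,z',\,1+z_n)$$
sends $\mathbf S$ into $\{|\zeta|\le r\}$, $\mathbf H$ into $\{|\zeta|=r\}$, and $o$ to $0$. Choose $\lambda(z)=\lambda_0/(1-z_n)$ so that $\lambda^{n+1}=e^{r^2}\operatorname{Jac}c$.

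Since $\mathbf S$ is unbounded, we push its end out of the polydisc, as one does when exposing a boundary point [DFW]. Define
$$v(z)=-\eta(1+z_n),\qquad\Lambda_z(w)=\bigl(w_1+v(z)(w_1+\eta),\,w_2,\dots,w_n\bigr),$$
and set
$$f_0(z)=\Lambda_z(c(z)),\qquad f_p=\Lambda_p\circ f^{c(p)},\qquad g_0=h_A\circ c,\qquad g_p=g^{A'(A,c(p))}.$$
On $\mathbf S$ we have $\operatorname{Re}v\ge-\eta$. Since $\operatorname{Jac}f_0=(1+v)\operatorname{Jac}c$, the map $f_0$ is étale there. For both $f$ and $g$, the two sides of (5) have the same value and the same Jacobian at $w=0$.

If $z\in\mathbf S$ and $\|\Lambda_z(w)\|\le1$, then
$$\|w\|\le(1-\eta)^{-1}+\eta<1+3\eta,\qquad|w_1+\eta|\le2/|1+v(z)| .$$
Also $c_1(z)\to0$ as $z\to\infty$ in $\mathbf S$. Let $k$ be the first coordinate of $f$. For a large $N$, these facts give:

- (E1) $\|f_p\|>1$ on $\partial K$;
- (E2) $\|f_0(z)\|>1$ if $z\in\mathbf S$ and $|1+z_n|\ge N$;
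- (E3) $\|f_p\|>1$ on $K\cap\{\operatorname{Re}k\ge-\eta/4\}$ if $|1+p_n|\ge N$.

Take
$$\Pi=\{\rho\le\tfrac14,\ |1+z_n|\le N+2\},\qquad \Pi'=\{\rho\le\tfrac12,\ |1+z_n|\le N+3\}.$$

**Step 3. Matching the jets.** Consider the $q$-jets at $0$ of
$$y\longmapsto g_p^{-1}\bigl(g_0(p*(\lambda(p)^{-1}\cdot y))\bigr),$$
and the analogous jets for $f$. Their linear parts lie in $SL_n$. For $f$, they are defined on the contractible space $\mathbf H$. For $g$, they are the product of $S$ with a matrix defined on $\mathbf H$. Both families are therefore null-homotopic.

Apply Lemma 3.3 to the disjoint union of the two families, with $p\in\Pi'\cap\mathbf H$ and $A\in\mathcal T$. Compose $f_p$ and $g_p$ with the corresponding maps $Q_\tau$, compose $k$ with $P$, and call the new model $(K,t)$. Both families are adapted to this model and satisfy (5). If the $Q_\tau$ are close enough to $P$, then (E1) and (E3) still hold.

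Let
$$L=K\cap\bigl(\{t=0\}\cup\{\operatorname{Re}k\le-\eta/4\}\bigr).$$
For large $m$, the modulus of $te^{mk}$ is larger at $0$ than anywhere on $L$. By the Oka–Weil theorem, $0\notin\hat L$. After the change of coordinates of Lemma 3.4, we may thus assume $L\subset B$.

**Step 4. Gluing.** Apply Proposition 3.5 with $M=\mathbf C^n$ and with $M=U$, using the same $\delta$. We obtain a map $\tilde f$ and a family $\tilde g^A$ near $K_\delta$, all with the same ramification divisor.

Put $C_0=\{z\in K_\delta:\|\tilde f(z)\|\le1\}$, and take $\varepsilon$ and $\delta$ small. By (i) and (E1), we have $\rho<1/4$ and $y_\delta\in\operatorname{int}K$ on $C_0$. By (E2) and (E3), $y_\delta\in B$ on $C_0\cap\{|1+z_n|\ge N+1\}$. The components of this last set are small by (i), so no continuum in $C_0$ crosses the shell $N+1\le|1+z_n|\le N+2$. Hence the component of $o$ in $C_0$ lies in the interior of $K_\delta$.

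By compactness, for small $\eta'>0$ the same holds for the component $\tilde K$ of $o$ in
$$\{z\in K_\delta:\|\tilde f(z)\|\le1+\eta'\}.$$
This set is polynomially convex by the Oka–Weil theorem, and hence so is its component $\tilde K$. On $\partial\tilde K$ we have $\|\tilde f\|=1+\eta'$. In the affine coordinate $dc(o)(z-o)$, the pair $(\tilde K,\tilde f)$ is a cover, and $\tilde g^A$ has the $1$-jet of $h_A$ at the origin. This proves $(\mathcal P_a)$. □

## 4. Proof of the gluing proposition

We keep only the notation of §3.3. Give the coordinates the weights $d_1=\dots=d_{n-1}=1$ and $d_n=2$.

### 4.1 A periodic map

Consider the lattice
$$\Gamma=\{\gamma\in\mathbf H:\ \gamma'\in\mathbf Z[i]^{n-1},\ \operatorname{Im}\gamma_n\in\mathbf Z\}.$$
The quotient $Z=\Gamma\backslash\mathbf C^n$ is a $\mathbf C^*$-bundle over $A=(\mathbf C/\mathbf Z[i])^{n-1}$. A function $\theta(z')e^{2\pi kz_n}$ is $\Gamma$-invariant exactly when $\theta\in H^0(A,\mathcal N^k)$, where $\mathcal N$ is a line bundle representing twice the principal polarization.

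Choose $\theta_j\in H^0(A,\mathcal N^{2d_j})$, $1\le j\le n$, without common zeros. Define
$$\Theta_j=\theta_j(z')e^{4\pi d_jz_n},\qquad F(z)=z+\Theta(z)-\Bigl(0,\ \frac1{4\pi}\sum_{j<n}\partial_j\Theta_j\Bigr),\qquad T=\operatorname{Jac}F .$$
Since $\mathcal N$ is ample, $[\theta]:A\to\mathbf P(1,\dots,1,2)$ is finite. Moreover
$$\Theta(z',z_n+\tau)=e^{4\pi\tau}\cdot\Theta(z),\qquad\sum|\Theta_j|^{1/d_j}\asymp e^{4\pi\rho}.$$
Thus $\Theta:Z\to\mathbf C^n\setminus\{0\}$ is finite and proper.

Differentiating the invariance of $\Theta_j$, for $j<n$, gives
$$(\partial_j\Theta_j)(\gamma*z)=\partial_j\Theta_j(z)+4\pi\bar\gamma_j\Theta_j(z).$$
It follows that $F(\gamma*z)=\gamma*F(z)$, and that $T$ is invariant. Invariant estimates can therefore be checked on a fundamental set $\mathcal D$ where $z'$ and $\operatorname{Im}z_n$ are bounded. With $R=1+e^{4\pi\rho}$, we find
$$z^{-1}*F(z)=\Theta(z)+(0,O(R)),\qquad T=\operatorname{Jac}\Theta+O(R^n). \tag{6}$$

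Choose a regular value of $\Theta$. Let $\vartheta$ be a finite sum of invariant functions $\theta(z')e^{2\pi kz_n}$, $k\ge0$, that separates the points of the corresponding fibre in $Z$. We take $B$ to be a ball about this value, so small that $0\notin\bar B$ and:

- there are local inverses $\sigma_1,\dots,\sigma_e$ of $\Theta$ near $\bar B$, with values in $\mathbf C^n$, such that $\Theta^{-1}(B)$ is the disjoint union of the sets $\gamma*\sigma_i(B)$;
- the numbers $\vartheta(\sigma_i(y))$ are distinct for each $y\in\bar B$.

### 4.2 Lipschitz functions

Call a holomorphic function $u$ *Lipschitz* if
$$du=\sum_jD_ju\ dF_j$$
with holomorphic coefficients $D_ju$. Such functions form a sheaf of rings, which contains the functions of $F$ and the multiples of $T^2$. The Jacobian of a map with Lipschitz components is divisible by $T$.

Put $\nabla_j=D_j-\bar z_jD_n$ for $j<n$, and $\nabla_n=D_n$. If $u=a\circ F$, then $\nabla u(z)$ is the differential of $w\mapsto a(z*w)$ at $w=z^{-1}*F(z)$. In particular, $\nabla$ commutes with $\Gamma$.

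For $\xi\in\mathbf C^{n-1}$, set $e_\xi(z)=\exp(i\operatorname{Re}\sum_{j<n}\xi_jz_j)$. The next lemma determines $q$.

**Lemma 4.1.** *There is $q\ge3$ with the following property. For every monomial $w^\alpha$ of weight $m\ge q$ and all small $\xi$, there is an entire Lipschitz function $u_{\alpha,\xi}$ with*
$$|u_{\alpha,\xi}-e_\xi\Theta^\alpha|\le C_\alpha(|\xi|+R^{-1/2})R^m,$$
$$|\nabla_ju_{\alpha,\xi}-e_\xi(\partial_jw^\alpha)(\Theta)|\le C_\alpha(|\xi|+R^{-1/2})R^{m-d_j}.$$

**Proof.** *Compactification.* Compactify $Z$ to a $\mathbf P^1$-bundle $\bar Z$ by adding sections $A_0$ at $\rho=-\infty$ and $A_\infty$ at $\rho=+\infty$. A local equation of $A_\infty$ is $s=e^{-2\pi z_n}$.

Let $\Omega$ be the sheaf of $1$-forms with logarithmic poles along $A_0+A_\infty$. Let $\mathcal E\subset\Omega$ be generated by the $dF_j$ away from $A_\infty$, and by the $s^{2d_j}dF_j$ near it. This is a well-defined locally free subsheaf. It equals $\Omega$ near $A_0$. It also equals $\Omega$ at the general point of $A_\infty$, because $\operatorname{Jac}\Theta\not\equiv0$.

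Suppose that $u$ is Lipschitz and $s^{2m}u$ extends holomorphically across $A_\infty$. Then $s^{2m}du\in\Omega$, and its coefficients in the basis of $\mathcal E$ have no polar divisor. Thus
$$s^{2m-2d_j}D_ju\ \text{ is holomorphic across }A_\infty. \tag{7}$$
In particular, $\mathcal L=\{u\in\mathcal O_{\bar Z}:du\in\mathcal E\}$ is the sheaf of holomorphic functions on $\bar Z$ that are Lipschitz on $Z$.

*The space $(\bar Z,\mathcal L)$.* We claim that near each point there is a finite map whose components lie in $\mathcal L$. Near $A_0$, coordinates will do.

Near a point of $A_\infty$, take $G=F_j$ if $\theta_j\neq0$ there for some $j<n$. Otherwise $\theta_n\ne0$, and we solve
$$G^2+\tfrac1{4\pi}\log G=F_n$$
with $s^2G$ a holomorphic unit. This is possible by the implicit function theorem, since the terms in $\log s$ cancel.

In either case $H=F_n-\frac1{4\pi}\log G$ is single-valued, and $s^4H$ is holomorphic with value $\theta_n$ on $A_\infty$. The functions
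$$1/G,\qquad F_j/G\quad(j<n),\qquad H/G^2$$
are holomorphic, and off $A_\infty$ they are locally functions of $F$. They define a finite map, because $[\theta]$ is finite.

This also shows that $F$ has discrete fibres where $\rho$ is large. By (6), the part of a fibre where $\rho$ is bounded above is bounded in $\mathbf C^n$. So no fibre has positive dimension, and on $Z$ we may use $F$ itself. The claim is proved.

For such a finite map $\pi$, the sheaf $\pi_*\mathcal L$ is the kernel of
$$d:\pi_*\mathcal O\longrightarrow\pi_*(\Omega/\mathcal E).$$
This map is linear over the holomorphic functions on the target of $\pi$. Hence $\pi_*\mathcal L$ is a coherent algebra. Since the stalks of $\mathcal L$ are local rings, the analytic spectrum of this algebra has the same points as the source of $\pi$. Therefore $Z^\flat=(\bar Z,\mathcal L)$ is a compact complex space, and $\bar Z\to Z^\flat$ is a finite bijection.

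*Vanishing.* Let $\mathcal M$ be the invertible $\mathcal L$-module generated by $G$ near $A_\infty$, by $1/s$ near $A_0$, and by $1$ elsewhere. Its pull-back to $\bar Z$ is $\mathcal O(2A_\infty-A_0)$. This is the tautological bundle on $\mathbf P(\mathcal N\oplus\mathcal N^2)$, so it is ample.

For every coherent sheaf $\mathcal G$ on $Z^\flat$, it follows that
$$H^i(Z^\flat,\mathcal G\otimes\mathcal M^m)=0\qquad(i>0,\ m\gg0).$$
To see this, argue by induction on the dimension of the support. After filtering, assume that $\mathcal G$ is a module over its reduced support $V$, and let $V'\subset\bar Z$ be the reduced preimage. The map $V'\to V$ is generically an isomorphism. So the kernel and cokernel of
$$\mathcal Hom_{\mathcal O_V}(\mathcal O_{V'},\mathcal G)\longrightarrow\mathcal G$$
have smaller support, while Serre's theorem on $\bar Z$ applies to the source.

Let $\mathcal I\subset\mathcal L$ be the ideal of $A_\infty$. Choose $q\ge3$ so that $H^1(\mathcal M^m)=H^1(\mathcal I\mathcal M^m)=0$ for all $m\ge q$.

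*The sections.* The local sections $F_1^{\alpha_1}\cdots F_{n-1}^{\alpha_{n-1}}H^{\alpha_n}$ of $\mathcal M^m$ all have leading term $\Theta^\alpha$ along $A_\infty$. They define a section of $\mathcal M^m/\mathcal I\mathcal M^m$, which lifts to a global section $u_{\alpha,0}$. On $A_\infty$,
$$s^{2m}u_{\alpha,0}=\theta^\alpha,\qquad s^{2m-2d_j}D_ju_{\alpha,0}=(\partial_jw^\alpha)(\theta).$$
The second identity holds at the general point by comparing logarithmic differentials, and then everywhere by (7). Since $|s|\asymp R^{-1/2}$ near $A_\infty$ on $\mathcal D$, this gives the estimates for $\xi=0$.

Finally, twist $\mathcal M^m$ by the flat line bundles attached to the characters $\chi\in\operatorname{Hom}(\mathbf Z[i]^{n-1},\mathbf C^*)$. Since $H^1(\mathcal M^m)=0$, Grauert's base change theorem extends $u_{\alpha,0}$ to a holomorphic family of sections for $\chi$ near $1$. Let $u_{\alpha,\xi}$ correspond to $\chi=e_\xi$.

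On $\mathcal D$, the function $u_{\alpha,\xi}-u_{\alpha,0}$ is $O(|\xi|R^m)$. By (7), with holomorphic dependence on $\chi$, its derivatives $D_j$ are $O(|\xi|R^{m-d_j})$. This gives the estimates on $\mathcal D$. They hold everywhere because $e_\xi$ is unitary. □

### 4.3 Rescaling and approximation

Put $z^\delta=\delta^{-1}\cdot z$ and
$$F_\delta(z)=\delta\cdot F(z^\delta),\quad\Theta_\delta(z)=\delta\cdot\Theta(z^\delta),\quad T_\delta(z)=T(z^\delta),\quad y_\delta=\lambda\cdot\Theta_\delta .$$
Then $T_\delta=\operatorname{Jac}F_\delta$. For functions of $z$, Lipschitz functions and $\nabla$ are now defined using $F_\delta$. Rescaling multiplies $\nabla_j$ by $\delta^{-d_j}$.

**Proof of Proposition 3.5(i).** On $\mathbf S$ we have $\Theta_\delta=O(\delta)$. Wherever $y_\delta$ is bounded, $R(z^\delta)=O(1/\delta)$, and therefore $\rho(z)\le O(\delta^2\log(1/\delta))$. Next,
$$y_\delta(z)=\Theta(\tilde z),\qquad\text{where }\ \tilde z=z^\delta+\bigl(0,\tfrac1{4\pi}\log(\delta\lambda(z))\bigr).$$
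The map $z\mapsto\delta\cdot\tilde z$ tends to the identity near $\Pi'$. Those sets $\delta\cdot(\gamma*\sigma_i(B))$ that meet a fixed compact set have diameter $O(\delta)$. This proves (i). □

Call the components of $y_\delta^{-1}(B)$ that meet $\Pi$ *sheets*. There are finitely many, indexed by pairs $\iota=(\gamma,i)$. For small $\delta$, the map $y_\delta$ sends each sheet isomorphically onto $B$; let $z_\iota$ be the inverse. By (6),
$$|T_\delta|\asymp\delta^{-n-1}\quad\text{on the sheets.} \tag{8}$$

We turn to (ii). Use Lemma 3.2 to lift $g_0$ and $g_p$ to maps $G_0$ and $G_p$ into $\hat M\subset\mathbf C^N$ that still satisfy (5).

Choose bounded Stein neighbourhoods $K\subset W_2\Subset W_1\Subset W$ with $\bar W\cap\{t=0\}\subset B$, such that the $G_p$ are defined near a polynomially convex compact neighbourhood of $\bar W$. Choose also a compact neighbourhood $\Pi''\subset\operatorname{int}\Pi'$ of $\Pi$, and put $\Omega_\delta=\Pi''\cap y_\delta^{-1}(W)$.

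Let $a(z,w)$ be a polynomial in $w$ whose coefficients are continuous functions of $z\in\Pi'$. Say that $a$ is *realizable* if there are entire Lipschitz functions $a_\delta$ such that
$$a_\delta(z)-a(z,\Theta_\delta(z))\to0,\qquad\nabla a_\delta(z)-\partial_wa(z,\Theta_\delta(z))\to0$$
uniformly on $\Omega_\delta$ as $\delta\to0$. Realizable polynomials form an algebra. By (6), the components of $z*w$ are realized by those of $F_\delta$.

**Lemma 4.2.** *If $c$ is continuous and $w^\alpha$ has weight at least $q$, then $c(z)w^\alpha$ is realizable.*

**Proof.** Let $\mathcal A\subset C(\Pi')$ be the space of functions $c$ for which this holds for all such $\alpha$. It is closed, by a diagonal argument.

By Lemma 4.1, the functions $\delta^mu_{\alpha,\delta\xi}(z^\delta)$ realize $e_\xi w^\alpha$, with errors $O(\delta^{1/2})$. Hence $\mathcal A$ contains all continuous functions of $z'$. The identity
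$$z_n=(z*w)_n-w_n+\sum_{j<n}\bar z_jw_j$$
then shows, by induction on $l$, that $\mathcal A$ contains $z_n^lc(z')$ for every continuous $c$.

The space $\mathcal A$ also contains the functions vanishing on $\mathbf H$. For these, take $a_\delta=0$: at each point of $\Omega_\delta$, either $\Theta_\delta=O(\delta)$ or $|\rho|=o(1)$. Since $\bar z_n=-z_n-|z'|^2$ on $\mathbf H$, the Stone–Weierstrass theorem finishes the proof. □

Approximate $G_0$ near the convex set $\Pi'\cap\mathbf S$ by a polynomial map $\tilde G_0$. By (5), the difference
$$G_p(\lambda(p)\cdot w)-\tilde G_0(p*w)$$
has a small $q$-jet at $0$. By the Oka–Weil theorem and a partition of unity, it is therefore close, for $\lambda(p)\cdot w$ near $\bar W$, to a finite sum $\sum_{|\alpha|>q}c_\alpha(p)w^\alpha$ with continuous coefficients. Extend the $c_\alpha$ to $\Pi'$, and realize
$$\tilde G_0(z*w)+\sum c_\alpha(z)w^\alpha .$$
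For every $\varepsilon>0$ and all small $\delta$, we obtain an entire Lipschitz map $G$ with the following property on $\Omega_\delta$.

**(A)** *If $\rho(z)\le0$, then $(G,\nabla G)(z)$ is $O(\varepsilon)$-close to the value and differential of $w\mapsto G_0(z*w)$ at $0$. If $\rho(z)\ge0$, it is $O(\varepsilon)$-close to those of $w\mapsto G_p(\lambda(p)\cdot w)$ at $\Theta_\delta(z)$, where $p=p(z)$.*

Near $o$, the map $F_\delta$ tends to the identity. Adding an affine function of $F_\delta$ with coefficients $O(\varepsilon)$, we arrange that $G$ and $G_0$ have the same $1$-jet at $o$.

### 4.4 Interpolation along the ramification

It remains to restore the ramification along $\{t\circ y_\delta=0\}$. In this subsection, all constants are independent of $\varepsilon$ and $\delta$.

**Lemma 4.3.** *There are holomorphic functions $\Lambda_{\gamma,i}(z,y)$ on $\mathbf C^n\times B$ that equal $1$ at $z=\gamma*\sigma_i(y)$ and vanish at the other points of $\Theta^{-1}(y)$. Moreover, for each $\rho_0$, the sum $\sum_{\gamma,i}\sup_{y\in B}|\Lambda_{\gamma,i}(z,y)|$ is bounded on $\{\rho\le\rho_0\}$.*

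**Proof.** Let $\varsigma$ be the Weierstrass sigma function of $\mathbf Z[i]$. It has simple zeros on the lattice, $\varsigma'(0)=1$, and $|\varsigma(v)|\le Ce^{\pi|v|^2/2}$. With $v=z-\sigma_i(y)$, put
$$\Lambda_i(z,y)=\prod_{l\ne i}\frac{\vartheta(z)-\vartheta(\sigma_l(y))}{\vartheta(\sigma_i(y))-\vartheta(\sigma_l(y))}\ \prod_{j<n}\frac{\varsigma(v_j)}{v_j}\ \Bigl(\frac{\sinh\pi v_n}{\pi v_n}\Bigr)^2e^{20v_n},$$
and $\Lambda_{\gamma,i}(z,y)=\Lambda_i(\gamma^{-1}*z,y)$. The first factor vanishes on the other $\Gamma$-orbits in the fibre. At each remaining point other than $\sigma_i(y)$, one of the next two factors vanishes.

On $\{\rho\le\rho_0\}$, the function $\vartheta$ is bounded and $\operatorname{Re}v_n\le C-|z'|^2/2$. Hence
$$|\Lambda_i(z,y)|\le Ce^{-|z'|^2}(1+|\operatorname{Im}z_n|)^{-2}.$$
The sums of the right side over $\Gamma$-orbits are uniformly bounded. □

**End of the proof of Proposition 3.5.** By Cartan's Theorem B, each holomorphic function on $B\cap W$ is congruent modulo $t^2$ to one on $W$. A bounded surjection of Hilbert spaces has a bounded right inverse. So there is a bounded linear operator $\mathcal X$, from $L^2$ holomorphic functions on $B\cap W$ to those on $W_1$, such that
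$$\mathcal Xb\equiv b\pmod{t^2}\quad\text{on }B\cap W_1 .$$

Choose an affine function $\ell$, with bounded coefficients, such that $\ell(y_\delta(o))=0$ and $|\ell|\asymp1$ on $B$. For each sheet $\iota$, let $p_\iota=p(z)$ for some point $z$ of the sheet. For $y\in B\cap W$, set
$$b_\iota(y)=\frac{G_{p_\iota}(y)-G(z_\iota(y))}{T_\delta(z_\iota(y))^2\,\ell(y)^2}.$$
By (A) and (8), $b_\iota=O(\varepsilon\delta^{2n+2})$. Define
$$I(z,\,\cdot\,)=\mathcal X\Bigl(\sum_\iota\Lambda_\iota(z,\,\cdot\,)\,b_\iota\Bigr),\qquad h(z)=\ell(y_\delta(z))^2\,I(\tilde z,y_\delta(z)),\qquad\tilde G=G+T_\delta^2h .$$
The map $\tilde G$ is Lipschitz near $K_\delta$ and has the same $1$-jet as $G_0$ at $o$. On every sheet,
$$\tilde G\circ z_\iota\equiv G_{p_\iota}\pmod{t^2}. \tag{9}$$

We check that the correction is small. Where $y_\delta=\Theta(\tilde z)$ lies in $W_2$, the number $\rho(\tilde z)$ is bounded above, so Lemma 4.3 gives $h=O(\varepsilon\delta^{2n+2})$. Thus $T_\delta^2h=O(\varepsilon)$ there. For $z\in K_\delta$, the bound on $h$ holds at $z*(\delta\cdot w)$ for all $w$ in a ball of fixed radius.

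Work in the variable $z^\delta$, translated into $\mathcal D$. Cauchy's estimates give
$$|h|+|dh|=O(\varepsilon\delta^{2n+2}),\qquad|T|+|dT|=O(R^{n+1}).$$
By Cramer's rule, the coefficient of $dF_j$ in $T\,dz_l$ is $O(R^{n+1-d_j})$. Since $d(T^2h)=T(2h\,dT+T\,dh)$, returning to the variable $z$ yields
$$\nabla_j(T_\delta^2h)=O\bigl(\varepsilon(\delta R)^{2n+2-d_j}\bigr)=O(\varepsilon)\quad\text{on }K_\delta .$$
So $\tilde G$ satisfies (A) on $K_\delta$.

For small $\varepsilon$, the map $\tilde g=\varrho\circ\tilde G$ takes values in $M$ and has the required jet and approximation properties. To compute its ramification, fix a neighbourhood $N\Subset B\cap W_2$ of $K\cap\{t=0\}$, and let $z\in K_\delta$.

Suppose that $y_\delta(z)\notin N$. By (A), $d\varrho\circ\nabla\tilde G(z)$ is close to a fixed compact set of invertible linear maps. Hence $\operatorname{Jac}\tilde g$ is a unit times $T_\delta$ near $z$. The function $t\circ y_\delta$ does not vanish there.

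Suppose that $y_\delta(z)\in N$. Then $z$ lies on a sheet, where $T_\delta\ne0$. By (9), $\tilde G\circ z_\iota=G_{p_\iota}+t^2k$ on $B\cap W_2$, with $t^2k=O(\varepsilon)$. Division by $t^2$ is continuous, so $k$ and $dk$ are $O(\varepsilon)$ near $\bar N$. In local coordinates,
$$\operatorname{Jac}(\tilde g\circ z_\iota)=\operatorname{Jac}g_{p_\iota}+t\,O(\varepsilon),$$
which is a unit times $t$.

In both cases, $R_{\tilde g}=\operatorname{div}T_\delta+\operatorname{div}(t\circ y_\delta)$.

Finally, suppose that the data vary in a family. A partition of unity in the parameter gives a family of maps $G$ satisfying (A). The two subsequent corrections depend continuously on the data, and all the estimates are uniform by compactness. This completes the proof of Proposition 3.5, and with it the proofs of Theorems 1, 2 and 3. □
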